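\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Hydrodynamic limit of affine Toda field equations]
{A tropical three-term identity and the hydrodynamic limit of
the sinh-Gordon and affine Toda field equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the affine Toda field equation of type $A^{(1)}_{n-1}$,
which contains the sinh-Gordon and Tzitz\'eica equations, has a
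hydrodynamic limit for all times. The initial data are arbitrary, subject
only to locally bounded energy and to the existence of the limit at time
zero. The limit is the unique solution of a problem for subharmonic
functions in the spectral plane, which we derive from a tropical
three-term identity for the transfer matrices. In particular the
semiclassical limit exists for all smooth data and all times.
\end{abstract}

\keywords{affine Toda field equation, generalized hydrodynamics,
semiclassical limit, total positivity, ultra-discrete limit}

\maketitle

\section{Introduction}

\subsection{Background and main results}

Fix $n\ge2$. The affine Toda field equation of type $A^{(1)}_{n-1}$, or
periodic two-dimensional Toda lattice \cite{MOP}, is
\begin{equation}\label{toda}
 \ve^2(\partial_t^2-\partial_x^2)q_j=2(a_j^2-a_{j-1}^2),
 \qquad a_j=e^{q_{j+1}-q_j},\qquad j\in\Z/n\Z,
\end{equation}
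where the $q_j$ are real and $\sum_jq_j=0$. For $n=2$ it is the
sinh-Gordon equation, and for $n=3$, $q_2=0$ it is the Tzitz\'eica
equation. The parameter $\ve>0$ is the ratio of the microscopic scale to
the scale of observation. As $\ve\to0$ the solutions oscillate rapidly,
and one asks whether their local averages converge and what determines
the limit. This is the problem of the semiclassical limit if the data are
fixed, and of the Euler-scale hydrodynamic limit if the data oscillate
as well.

For the sinh-Gordon equation there are two formal answers: the
modulation equations of Forest and McLaughlin \cite{FM}, and the
generalized hydrodynamics of Bastianello, Doyon, Watts and Yoshimura
\cite{BDWY}, which adapts the theory of \cite{BCDF,CDY} to classical
fields. Rigorous results for all times concern other equations. The
method of Lax and Levermore \cite{LL} treats KdV, the defocusing
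nonlinear Schr\"odinger equation \cite{JLM} and the Toda chain
\cite{DM}, for data of special shape and after a modification of the
scattering data. General data were treated for the Benjamin--Ono equation
in \cite{Ge}, and very recently for KP and KdV in \cite{Airy}. The
effective velocities of the Toda chain in thermal equilibrium were
justified in \cite{Ag}. For the sine-Gordon equation, special data were
studied for small times in \cite{BM}. We know of no proof that the limit
exists for the sinh-Gordon equation with general data, nor for
\eqref{toda} with $n\ge3$, where the spectral problem has higher rank
and is not self-adjoint.

The aim of this paper is to give such a proof for every $n$. We describe
the macroscopic state by the exponential growth rates $R_k(p;z)$,
$1\le k\le n-1$, of the $k\times k$ minors of the transfer matrix. Here
$p=(x,t)$, and $z$ is the spectral parameter. These rates encode the
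local density of states. We show that if the energy is locally bounded
and the rates exist at $t=0$, then they exist for all $t$ and are the
unique solution of an explicit problem in the $z$-plane
(Theorem~\ref{main}). The energy and momentum densities converge at all
times if they do so initially, and their limits are computed from $R_1$
(Theorem~\ref{energy}). The results apply to all smooth semiclassical
data (Example~\ref{wkb}), and to two stationary ergodic states of finite
mean energy joined at a point (Example~\ref{partition}). They do not
apply to thermal Gibbs states, whose energy density is infinite.

The proof has two ingredients. First, total positivity takes the place of
self-adjointness and confines the zeros of the $k\times k$ minors to a
half-line $\Gamma_k$ (Proposition~\ref{zeros}). Second, the
ultra-discrete limit of a three-term Pl\"ucker relation shows that, with
$G_k=2R_k-R_{k-1}-R_{k+1}$,
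\begin{equation}\label{key}
 |G_k(p;z)-G_k(p';z)|\quad\text{is subharmonic in $z$ near $\Gamma_k$}
\end{equation}
for any two points $p,p'$ of space-time (Theorem~\ref{tropical}). Letting
$p'$ run over the initial line, we obtain uniqueness in the manner of
Kruzhkov \cite{Kr}. The ultra-discretization of a signed three-term
identity is a technique of Inoue and Takenawa \cite{IT}, who applied it
to Fay's trisecant identity and excluded cancellation by tracking signs.
In our case cancellation can occur only for a null set of $z$.

\subsection{Lax pair and energy}

Throughout, $q=q^\ve$ is a $C^2$ solution of \eqref{toda} on $\R^2$. We
omit the index $\ve$ when possible. Set
\[
 b=\ve q_t,\qquad c=\ve q_x,\qquad V=\sum_ja_j^2,\qquad
 K_\pm=\tfrac12|b\pm c|^2 .
\]
Then \eqref{toda} gives
\begin{equation}\label{cons}
 (\partial_t\mp\partial_x)(K_\pm+V)=\mp2\,\partial_xV .
\end{equation}
The energy density $e=V+\frac12(K_++K_-)$ and the momentum density
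$m=\frac12(K_+-K_-)$ therefore satisfy $e_t=m_x$. We always assume
\begin{equation}\tag{H1}
 \sup_{0<\ve\le1}\int_{-r}^{r}e^\ve(x,0)\,dx<\infty
 \qquad\text{for every }r>0 .
\end{equation}

For $z\in\C^*$ let $\mathcal E_z$ be the space of sequences
$(\psi_j)_{j\in\Z}$ with $\psi_{j+n}=z\psi_j$. We identify it with $\C^n$
through $(\psi_1,\dots,\psi_n)$. Equation \eqref{toda} is the
compatibility condition of
\begin{equation}\label{lax}
\begin{split}
 \ve\,\partial_x\psi_j&=a_j\psi_{j+1}+a_{j-1}\psi_{j-1}+b_j\psi_j,\\
 \ve\,\partial_t\psi_j&=a_j\psi_{j+1}-a_{j-1}\psi_{j-1}+c_j\psi_j .
\end{split}
\end{equation}
The transfer matrix is defined by $\psi(p')=T(p',p;z)\psi(p)$. It is
holomorphic in $z\in\C^*$ and has determinant $1$. Along a line
$dt=v\,dx$, the system \eqref{lax} reads
\begin{equation}\label{line}
 \ve\frac{d\psi_j}{dx}=(1+v)a_j\psi_{j+1}+(1-v)a_{j-1}\psi_{j-1}
 +(b_j+vc_j)\psi_j .
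\end{equation}

\subsection{Ultra-discrete limit and subharmonic functions}

The ultra-discrete limit of a family $f^\ve$ is
$\lim_{\ve\to0}\ve\log|f^\ve|$. If two families have different limits,
then their sum and their difference have the larger of the two as limit.

We call a locally integrable function subharmonic if its distributional
Laplacian is nonnegative. We use three standard facts.
\begin{itemize}
\item[(S1)] If subharmonic functions on a domain are locally uniformly
bounded above and converge a.e.\ to a finite limit, then they converge in
$L^1_\loc$ and the limit is subharmonic (see \cite[Theorem 4.1.9]{Ho}).
\item[(S2)] A locally bounded subharmonic function $f$ lies in
$H^1_\loc$, and $\int\nabla f\cdot\nabla\eta\le0$ for every compactly
supported $\eta\ge0$ in $H^1$.
\item[(S3)] A bounded subharmonic function on $\C^*$ is constant.
\end{itemize}

\subsection{Content}

In \S2 we locate the zeros of the minors of $T$, construct the growth
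rates along subsequences, and prove \eqref{key}. In \S3 we show that
\eqref{key} determines the rates, and we deduce the limit theorems and
the examples. Appendix~A contains the estimates at $z=0$ and $z=\infty$.

\subsection{Notations}

For $p=(x,t)$ and $p'=(x',t')$ we write $p\prec p'$ if $x'-x>|t'-t|$. The
origin is $o$. We set
\begin{align*}
 \Gamma_k&=\{z\in\R\mid(-1)^kz>0\},\qquad D_k=\C^*\setminus\Gamma_k,\\
 \tau_{IJ}(p',p;z)&:\ \text{the minor of $T(p',p;z)$ with rows $I$ and
 columns $J$},\\
 N_k(p',p;z)&=\ve\log\|\wedge^kT(p',p;z)\|,\\
 h_k(z)&:\ \text{the sum of the $k$ largest real parts of the $n$ roots
 of $\lambda^n=z$}.
\end{align*}
Thus $\Gamma_k$ and $\Gamma_{k+1}$ are opposite half-lines, and $h_k$ is
harmonic in $D_k$. Norms are Euclidean or operator norms. Unless stated
otherwise, $1\le k\le n-1$ and $|I|=|J|=k$. Constants $C$ do not depend
on $\ve$.

\section{Transfer matrices and their ultra-discrete limit}

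\subsection{Minors of the transfer matrix}

\begin{lemma}\label{bounds}
The following hold uniformly on compact subsets of $\R^2$ and of $\C^*$.
\\
{\rm(i)} On every segment with $dt=v\,dx$ and $|v|\le1$,
\[
 \int\bigl(V+(1+v)K_++(1-v)K_-+|b+vc|^2\bigr)\,dx\le C .
\]
{\rm(ii)} $C^{-1}\ve^{n-1}\le a_j\le C\ve^{-1}$. In particular
$\ve q^\ve\to0$.
\\
{\rm(iii)} $|N_k(p',p;z)|\le C|p-p'|^{1/2}$, and $N_k$ is H\"older
continuous in $(p,p')$, uniformly in $\ve$.
\end{lemma}

\begin{proof}
(i) The form $e\,dx+m\,dt$ is closed. On the segment it equals
$(e+vm)\,dx$, where
\[
 e+vm=V+\tfrac12(1+v)K_++\tfrac12(1-v)K_-\ge\tfrac12|b+vc|^2 .
\]
Extend the segment to a broken line from $(-r,0)$ to $(r,0)$ whose slopes
satisfy $|v|\le1$, and apply (H1).

(ii) On a horizontal unit interval, (i) bounds the integrals of $a_j$ and
of $\ve|\partial_xa_j|=a_j|c_{j+1}-c_j|$. This gives the upper bound. The
lower bound follows from $\prod_ja_j=1$.

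(iii) By \eqref{line}, (i) and the Cauchy--Schwarz inequality, the
transfer matrix along a segment with $|v|\le1$ and $x$-length $\delta$,
and its inverse, have norm at most $\exp(C\sqrt\delta/\ve)$. Any two
points are joined by two segments with $|v|=1$ of total length
$O(|p-p'|)$. Now use submultiplicativity of the norm.
\end{proof}

\begin{lemma}\label{positive}
For $p\prec p'$ and $z\in\Gamma_{k+1}$, all the minors
$\tau_{IJ}(p',p;z)$ are positive. Moreover
$\ve\log\tau_{IJ}-N_k\to0$, uniformly on compact sets of such $(p,p',z)$.
\end{lemma}

\begin{proof}
Consider the system induced by \eqref{line} on $\wedge^k\C^n$, along the
segment from $p$ to $p'$. Its off-diagonal coefficients correspond to
moving one element of $I\subset\Z/n\Z$ to a free neighbouring site. A
move across the end of the period carries the factor
$(-1)^{k-1}z^{\pm1}>0$. Hence these coefficients are positive, and by
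Lemma~\ref{bounds}(ii) they are at least $C^{-1}\ve^{n-1}$.

Any two $k$-subsets are joined by at most $n^2$ moves. Expand the
solution in the off-diagonal part and keep one term. On a subsegment of
$x$-length $\delta\le1$, every $k\times k$ minor is then at least
\[
 (\delta\ve^n/C)^{n^2}\exp(-C\sqrt\delta/\ve),
\]
and it is at most $\exp(C\sqrt\delta/\ve)$. Write $T=T_3T_2T_1$, where
$T_1$ and $T_3$ belong to end segments of $x$-length $\delta$. By the
Cauchy--Binet formula, every $\tau_{IJ}$ is positive, and
$\ve\log\tau_{IJ}$ differs from $\ve\log\|\wedge^kT_2\|$ by
$O(\sqrt\delta)+o(1)$. Let $\ve\to0$ and then $\delta\to0$.
\end{proof}

The next proposition is a periodic, complex version of the variation
diminishing property \cite{GK}. The functional in its proof is an angular
analogue of the count of sign changes used for cyclic systems in
\cite{MS}.

\begin{proposition}\label{zeros}
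If $p\prec p'$, then $\tau_{IJ}(p',p;z)\ne0$ for all $z\in D_k$.
\end{proposition}

\begin{proof}
By Lemma~\ref{positive} we may assume $z\notin\R$. For
$\psi\in\mathcal E_z$ without zero entries, set
\[
 \vartheta(\psi)=\sum_{j=1}^n|\Arg(\psi_{j+1}/\psi_j)| .
\]
Extend $\vartheta$ to $\mathcal E_z$ by taking the upper limit. The
extension is upper semicontinuous and invariant under nonzero scalar
multiples.

Step 1:
Call an invertible linear map $g$ of $\mathcal E_z$ \emph{diminishing} if
$\vartheta(g\psi)\le\vartheta(\psi)$ for all $\psi$. By density it
suffices to check this when $\psi$ and $g\psi$ have no zero entries.
Hence products and invertible limits of diminishing maps are diminishing.

Positive diagonal matrices are diminishing. So is the map which replaces
$\psi_j$ by $\psi_j+s\psi_{j\pm1}$, $s\ge0$, for $j$ in one residue
class. Indeed, it moves the direction of $\psi_j$ along a shortest arc
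towards that of $\psi_{j\pm1}$. One term of $\vartheta$ decreases by the
length of this move, and the other affected term increases by at most the
same amount. By \eqref{line} with $|v|<1$, the matrix $T(p',p;z)$ is a
limit of products of such maps, so it is diminishing.

Step 2:
If $\psi\ne0$ vanishes on $k$ residue classes, then
$\vartheta(\psi)\ge k\pi$. To see this, take $j$ with $\psi_j\ne0$.
Replace those $k$ zeros which lie between $j$ and $j+n$ by small numbers,
alternately antiparallel and parallel to $\psi_j$. Perturb any other
zeros arbitrarily, and use the triangle inequality for angles.

Step 3:
Order the roots $\lambda_1,\dots,\lambda_n$ of $\lambda^n=z$ by
increasing $|\Arg\lambda|$. Then
$(i-1)\pi<n|\Arg\lambda_i|<i\pi$. The sequences
$\phi_i=(\lambda_i^j)_j$ are eigenvectors of the operator
$(A\psi)_j=\psi_{j+1}+\psi_{j-1}$, and the real parts of the eigenvalues
$\lambda_i+\lambda_i^{-1}$ strictly decrease with $i$.

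Let $\psi\ne0$ lie in the span $P$ of $\phi_1,\dots,\phi_k$. As
$s\to+\infty$, the vector $e^{-sA}\psi$ converges projectively to some
$\phi_i$ with $i\le k$. Since $e^{sA}$ is diminishing,
\[
 \vartheta(\psi)\le\limsup_{s\to\infty}\vartheta(e^{-sA}\psi)
 \le\vartheta(\phi_i)=n|\Arg\lambda_i|<k\pi .
\]
By Step 2, for every diminishing $g$ no nonzero vector of $gP$ vanishes
on $k$ classes. In other words, no coordinate of
$(\wedge^kg)\Phi$ vanishes, where $\Phi=\phi_1\wedge\dots\wedge\phi_k$.

Step 4:
Take $g=Td_s$, where $d_s$ is diagonal with entries $s$ on $J$ and $1$
elsewhere. As $s\to\infty$,
\[
 s^{-k}\bigl((\wedge^kg)\Phi\bigr)_I\longrightarrow\tau_{IJ}\,\Phi_J,
\]
locally uniformly in the upper and lower half-planes, where $\Phi$ is
holomorphic. We have $\Phi_J\ne0$ by Step 3, and
$\tau_{IJ}\not\equiv0$ by Lemma~\ref{positive}. The claim follows from
Hurwitz's theorem.
\end{proof}

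\subsection{Growth rates}

\begin{proposition}\label{limit}
Every sequence $\ve\to0$ has a subsequence for which there are functions
$R_k(p;z)$, harmonic in $z\in D_k$, with $R_k(o;z)=0$ and
\begin{equation}\label{conv}
 \lim\ve\log|\tau_{IJ}(p',p;z)|=\lim N_k(p',p;z)=R_k(p';z)-R_k(p;z)
\end{equation}
for all $p\prec p'$ and all $I,J$, locally uniformly in $D_k$. Put
$R_0=R_n=0$ and $G_k=2R_k-R_{k-1}-R_{k+1}$. Then the following hold.
\\
{\rm(i)} $|R_k(p;z)-R_k(p';z)|\le C|p-p'|^{1/2}$ when $p,p'$ and $z$ stay
in compact subsets of $\R^2$ and $\C^*$.
\\
{\rm(ii)} $R_k(p;\cdot)\in H^1_\loc(\C^*)$.
\\
{\rm(iii)} $G_k(p;z)\le G_k(p';z)$ for $p\prec p'$ and $z\notin\R$.
\\
{\rm(iv)} For $p\prec p'$, the limit \eqref{conv} is determined by its
values at the rational points of $\Gamma_{k+1}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{bounds}(iii), we can choose a subsequence along which
$N_k(p',p;z)$ converges for all $p,p'$ and all rational
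$z\in\Gamma_{k+1}$.

Let $p\prec p'$. By Proposition~\ref{zeros}, $\ve\log\tau_{IJ}$ has a
holomorphic branch on $D_k$ which is real on $\Gamma_{k+1}$. Its real
part is locally bounded above, and it is bounded at each point of
$\Gamma_{k+1}$ by Lemmas~\ref{bounds} and \ref{positive}. These functions
thus form a normal family. By Vitali's theorem and Lemma~\ref{positive},
they converge to a holomorphic function $S_k(p',p;z)$ which does not
depend on $I,J$. This also gives (iv).

For $p\prec p'\prec p''$, the Cauchy--Binet formula and positivity give
\[
 S_k(p'',p)=S_k(p'',p')+S_k(p',p)
\]
on $\Gamma_{k+1}$, and hence on $D_k$. Any finite set of points has a
common predecessor for $\prec$. So
$R_k(p)=\operatorname{Re}\bigl(S_k(p,\ell)-S_k(o,\ell)\bigr)$ does not
depend on the choice of $\ell\prec p,o$, and \eqref{conv} holds.

Claim (i) follows from Lemma~\ref{bounds}(iii). The functions $N_k$ are
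subharmonic in $\C^*$. By (S1) and (i), $R_k(p)$ is a difference of two
locally bounded subharmonic functions, and (S2) gives (ii). Finally,
$N_k/\ve$ is the sum of the logarithms of the $k$ largest singular values
of $T$. It is therefore concave in $k\in\{0,\dots,n\}$, which gives
(iii).
\end{proof}

In the rest of this section we fix such a subsequence. The behaviour at
the two ends of $\C^*$ is that of the vacuum. We postpone the proof to
the appendix.

\begin{proposition}\label{ends}
The function
\[
 R_k(x,t;z)-(x+t)h_k(z)-(x-t)h_k(1/z)
\]
is bounded in $z\in D_k$, and is $O(|z|^{-1/n})$ as $z\to\infty$ along
$\Gamma_{k+1}$. Both bounds are locally uniform in $(x,t)$.
\end{proposition}

\subsection{Tropical three-term identity}

If $p$ and $p'$ are time-like separated, the matrix $T(p',p)$ has no
positivity. The following theorem is what relates the states at such
points.

\begin{theorem}\label{tropical}
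For any $p,p'\in\R^2$, the function $|G_k(p;z)-G_k(p';z)|$ is subharmonic
in $z\in D_{k+1}$.
\end{theorem}

\begin{proof}
Choose $\ell$ and $r$ with $\ell\prec p\prec r$ and
$\ell\prec p'\prec r$. Let $u_i$ and $v_i$ be the solutions of
\eqref{lax} which equal the $i$-th standard basis vector at $\ell$ and at
$r$ respectively. The determinant of $n$ solutions is constant on $\R^2$,
and we identify it with their exterior product. For $0\le i\le n$ set
\[
 \alpha_i=u_1\wedge\dots\wedge u_i,\qquad
 \beta_i=v_{i+1}\wedge\dots\wedge v_n,\qquad
 W_i=\alpha_i\wedge\beta_i .
\]

Step 1:
The number $W_i$ is a principal minor of $T(r,\ell)$. The coordinates of
$\alpha_i(p)$ are $i\times i$ minors of $T(p,\ell)$. By Jacobi's formula
for the minors of an inverse matrix, the coordinates of $\beta_i(p)$ are
$i\times i$ minors of $T(r,p)$, up to sign. Hence for $z\notin\R$ the
ultra-discrete limits of $W_i$, $\|\alpha_i(p)\|$ and $\|\beta_i(p)\|$
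are
\begin{equation}\label{three}
 R_i(r)-R_i(\ell),\qquad R_i(p)-R_i(\ell),\qquad R_i(r)-R_i(p).
\end{equation}

For $1\le i\le n$, define a linear form on the space of solutions by
$A_i(\xi)=\alpha_{i-1}\wedge\xi\wedge\beta_i$. Let $\|A_i\|_p$ be its
norm as a function of $\xi(p)$. The form vanishes on $u_1,\dots,u_{i-1}$,
and $A_i(u_i)=W_i$. The distance of $u_i(p)$ from the span of
$u_1(p),\dots,u_{i-1}(p)$ is $\|\alpha_i(p)\|/\|\alpha_{i-1}(p)\|$.
Therefore
\[
 |W_i|\,\frac{\|\alpha_{i-1}(p)\|}{\|\alpha_i(p)\|}
 \le\|A_i\|_p\le C\,\|\alpha_{i-1}(p)\|\,\|\beta_i(p)\| .
\]
By \eqref{three}, the two bounds have the same ultra-discrete limit, so
\begin{equation}\label{Anorm}
 \lim\ve\log\|A_i\|_p=R_{i-1}(p)-R_{i-1}(\ell)+R_i(r)-R_i(p).
\end{equation}
The same holds with $p'$ in place of $p$.

Step 2:
The skew form
$\omega(\xi,\eta)=\alpha_{k-1}\wedge\xi\wedge\eta\wedge\beta_{k+1}$ has
rank at most two. Its Pl\"ucker relation for the four solutions
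$u_k,v_{k+1},\xi,\eta$ is the three-term identity
\begin{equation}\label{plucker}
 W_k\,\omega(\xi,\eta)=A_k(\xi)A_{k+1}(\eta)-A_{k+1}(\xi)A_k(\eta).
\end{equation}
Let $\Omega(z)$ be the matrix of $\omega$ in the coordinates $\xi(p)$ and
$\eta(p')$. Its entries are polynomials in the entries of transfer
matrices. So $\ve\log\|\Omega(z)\|$ is subharmonic in all of $\C^*$, even
though $W_k$ has zeros on $\Gamma_k$. By Lemma~\ref{bounds} it is locally
bounded above, uniformly in $\ve$.

Divide \eqref{plucker} by $W_k$. By \eqref{three} and \eqref{Anorm}, for
$z\notin\R$ the norms of the two terms on the right have the
ultra-discrete limits $H+\frac12g$ and $H-\frac12g$. Here
$g=G_k(p')-G_k(p)$ and
\[
 H=R_{k+1}(r)-R_{k-1}(\ell)
 +\tfrac12\bigl(R_{k-1}(p)+R_{k-1}(p')-R_{k+1}(p)-R_{k+1}(p')\bigr).
\]
Note that $H$ is harmonic in $D_{k+1}$.

Step 3:
The function $g$ is harmonic off $\R$, and $g(\bar z)=g(z)$. If it
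vanishes identically, there is nothing to prove. Otherwise $g\ne0$ a.e.,
and wherever $g\ne0$ the two terms cannot cancel. Thus
\[
 \ve\log\|\Omega\|\longrightarrow H+\tfrac12|g|\qquad\text{a.e.}
\]
By (S1), $H+\frac12|g|$ is subharmonic. Hence $|g|$ is subharmonic in
$D_{k+1}$.
\end{proof}

\section{The hydrodynamic limit}

\subsection{The limit problem}

We now assume that the initial data have a macroscopic profile, in the
following sense:
\begin{itemize}
\item[(H2)] for all $k$, all $y>0$ and all rational $z\in\Gamma_{k+1}$,
the quantities $N_k((y,0),o;z)$ and $N_k(o,(-y,0);z)$ converge as
$\ve\to0$.
\end{itemize}
This condition involves only the initial data, and by
Proposition~\ref{limit} it always holds along a subsequence. By
Proposition~\ref{limit}(iv), it makes
\[
 G_k^0(y;z):=G_k(y,0;z)
\]
independent of the subsequence chosen in \S2.

\begin{definition}\label{problem}
Fix $(x,t)\in\R^2$. Let $f_1,\dots,f_{n-1}$ be real functions of $z$, and
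put $f_0=f_n=0$ and $g_k=2f_k-f_{k-1}-f_{k+1}$. We say that $f$ solves
Problem $(x,t)$ if the following hold for each $k$.
\begin{itemize}
\item[(a)] $f_k\in H^1_\loc(\C^*)$, and $f_k$ is harmonic in $D_k$.
\item[(b)] $G_k^0(x-|t|)\le g_k\le G_k^0(x+|t|)$ a.e.
\item[(c)] $|g_k-G_k^0(y)|$ is subharmonic in $D_{k+1}$ whenever
$|y-x|\le|t|$.
\item[(d)] $f_k(z)-(x+t)h_k(z)-(x-t)h_k(1/z)$ is bounded in $D_k$, and
tends to $0$ as $z\to\infty$ along $\Gamma_{k+1}$.
\end{itemize}
\end{definition}

\begin{theorem}\label{main}
Assume {\rm(H1)} and {\rm(H2)}. Then for every $p\in\R^2$, Problem $p$
has exactly one solution $(R_k(p;\cdot))_k$. For all $p\prec p'$ and all
$k$-subsets $I,J$,
\[
 \lim_{\ve\to0}\ve\log|\tau_{IJ}(p',p;z)|=R_k(p';z)-R_k(p;z)
\]
locally uniformly in $D_k$. Moreover, $\ve$ times the counting measure of
the zeros of $\tau_{IJ}(p',p;\cdot)$ converges vaguely on $\C^*$ to
$\frac1{2\pi}\Delta\bigl(R_k(p')-R_k(p)\bigr)$.
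\end{theorem}

\begin{proof}
Any subsequential limit $R(p)$ from Proposition~\ref{limit} solves
Problem $p$. Indeed, (a) and (b) follow from that proposition, (c) from
Theorem~\ref{tropical}, and (d) from Proposition~\ref{ends}. It is
therefore enough to prove uniqueness. Convergence of the whole family
then follows, and the last claim follows from (S1).

Let $f$ and $\tilde f$ be two solutions. We use the following lemma,
whose proof is given below.

\begin{lemma}\label{doubling}
The function $F=g_k-\tilde g_k$ satisfies
$\Delta(F^2)\ge2|\nabla F|^2$ in $D_{k+1}$.
\end{lemma}

Set $w_j=f_j-\tilde f_j$ and $d_j=w_j-w_{j-1}$ for $1\le j\le n$. By (d),
the function $Q=\sum_jd_j^2$ is bounded.

Fix a parity, and let $k$ run over the indices of that parity. The domain
$D_{k+1}$ is the same for all of them, and the $w_j$ with $j$ of the
other parity are harmonic there. The pairs $\{k,k+1\}$ are disjoint, and
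\[
 d_k^2+d_{k+1}^2=\tfrac12(w_{k+1}-w_{k-1})^2+\tfrac12(g_k-\tilde g_k)^2 .
\]
An unpaired $d_j$ is $w_1$ or $-w_{n-1}$, with an index of the other
parity, so it is harmonic in $D_{k+1}$. By Lemma~\ref{doubling} we obtain
\begin{equation}\label{Q}
 \Delta Q\ge2\sum_j|\nabla d_j|^2
\end{equation}
in $D_{k+1}$. The domains for the two parities cover $\C^*$, so \eqref{Q}
holds in $\C^*$. By (S3), $Q$ is constant. Then \eqref{Q} shows that all
the $w_j$ are constant, and they vanish by (d).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{doubling}]
Fix $0\le\chi\in C_c^\infty(D_{k+1})$ and $\delta>0$. By
Proposition~\ref{limit}(i), there are points
\[
 x-|t|=y_0\le y_1\le\dots\le y_L=x+|t|
\]
such that the functions $\gamma_i=G_k^0(y_i)$ satisfy
$|\gamma_{i+1}-\gamma_i|\le\delta$ near the support of $\chi$. Put
\[
 \mu_i=\bigl(\min[g_k-\gamma_i,\ \gamma_i-\tilde g_k]\bigr)^+,\qquad
 \eta_i=\chi\,(F-2\delta)^+\,\frac{\mu_i}{\max[\sum_j\mu_j,\ \delta/2]} .
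\]
The $\eta_i$ are nonnegative, bounded, compactly supported functions in
$H^1$.

By (b), at almost every point of the support of $\chi$ some $\gamma_i$
lies within $\delta/2$ of $\frac12(g_k+\tilde g_k)$. Where $F\ge2\delta$,
this gives $\mu_i\ge\delta/2$. Hence
$\sum_i\eta_i=\chi(F-2\delta)^+$.

On the set $\{\mu_i>0\}$ we have
$F=|g_k-\gamma_i|+|\tilde g_k-\gamma_i|$, so the two sides have the same
gradient a.e.\ there. Off this set, $\nabla\eta_i=0$ a.e. By (c) and
(S2),
\[
 \int\nabla F\cdot\nabla\eta_i
 =\int\nabla\bigl(|g_k-\gamma_i|+|\tilde g_k-\gamma_i|\bigr)
 \cdot\nabla\eta_i\le0 .
\]
Summing over $i$ and letting $\delta\to0$, we get
$\int\nabla F\cdot\nabla(\chi F^+)\le0$. Adding the same inequality with
$f$ and $\tilde f$ exchanged gives $\int\nabla F\cdot\nabla(\chi F)\le0$,
which is the claim.
\end{proof}

\begin{remark}
Theorem~\ref{tropical} is an integrated form of the kinetic equation of
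generalized hydrodynamics; compare the change of coordinates in
\cite{DSY}. Suppose that, near a point of $\R^2\times\Gamma_k$, the
function $G_k$ is continuous and the measure $\frac1{2\pi}\Delta R_k$ has
a continuous density $\nu_k$ on $\Gamma_k$. Suppose also that both are
$C^2$ in $(x,t)$ and that $\partial_xG_k\ne0$. Since
$\Delta G_k=2\Delta R_k$ there, the theorem gives
\[
 \bigl(G_k(p)-G_k(p')\bigr)\bigl(\nu_k(p)-\nu_k(p')\bigr)\ge0
 \quad\text{on }\Gamma_k .
\]
The gradients of $G_k$ and $\nu_k$ in $(x,t)$ are then parallel. So the
density of states $\varrho_k=\partial_x\nu_k$ satisfies
\[
 \partial_t\varrho_k+\partial_x(v_k^{\rm eff}\varrho_k)=0,\qquad
 v_k^{\rm eff}=-\partial_tG_k/\partial_xG_k .
\]
We do not prove this regularity, and none of our theorems uses it.
\end{remark}

\subsection{Energy and momentum}

\begin{theorem}\label{energy}
Assume {\rm(H1)} and {\rm(H2)}. Then each $(a_j^\ve)^2$ converges weakly
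in $L^1_\loc(\R^2)$ to $\bar V/n$, where
\begin{equation}\label{Vbar}
 \bar V=\frac n2\lim_{\rho\to+\infty}
 \rho\,(\partial_x-\partial_t)R_1(x,t;\rho^n)
\end{equation}
in the sense of distributions. Suppose in addition that
$(e^\ve\pm m^\ve)(\cdot,0)$ converge vaguely to measures $\kappa_\pm$.
Then for every $t\in\R$,
\[
 (e^\ve\pm m^\ve)(x,t)\longrightarrow
 \kappa_\pm(x\pm t)\mp2\,\partial_x\int_0^t\bar V(x\pm(t-s),s)\,ds
\]
vaguely in $x$.
\end{theorem}

\begin{proof}
Step 1:
Equation \eqref{toda} gives
\[
 2\sum_ja_j^2\log a_j
 =|b|^2-|c|^2-\tfrac12(\partial_t^2-\partial_x^2)|\ve q|^2 .
\]
Testing this identity and using Lemma~\ref{bounds}, we see that
$\sum_ja_j^2\log a_j$ is bounded in $L^1_\loc(\R^2)$. Hence $V^\ve$ is
locally uniformly integrable. Also, \eqref{toda} and $\ve q\to0$ show
that $a_j^2-a_{j-1}^2\to0$ in distributions. For the first claim it
remains to show that $V^\ve$ converges to \eqref{Vbar} in distributions.

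Step 2:
Fix a test function $\chi\ge0$, and a point $\ell$ with $\ell\prec p$ for
all $p$ in its support. Let $z=\rho^n$, let $\psi(p)$ be the first column
of $T(p,\ell;z)$, and put $\eta_j=e^{q_j}\rho^{-j}\psi_j$. This sequence
is positive and $n$-periodic, and
\begin{equation}\label{light}
\begin{split}
 \ve(\partial_x+\partial_t)\eta_j&=2\rho\,\eta_{j+1}+2(b_j+c_j)\eta_j,\\
 \ve(\partial_x-\partial_t)\eta_j&=2\rho^{-1}a_{j-1}^2\eta_{j-1}.
\end{split}
\end{equation}
By Lemmas~\ref{bounds} and \ref{positive} and Theorem~\ref{main},
$\ve\log\eta_j\to R_1(p)-R_1(\ell)$ uniformly on the support of $\chi$.
Since $\sum_j(b_j+c_j)=0$, the first equation gives
\[
 (\partial_x+\partial_t)\Bigl(\ve\sum_j\log\eta_j-n\rho(x+t)\Bigr)
 =2\rho\Bigl(\sum_j\frac{\eta_{j+1}}{\eta_j}-n\Bigr).
\]
We have $R_1-\rho(x+t)=O(1/\rho)$ by Proposition~\ref{ends}. Therefore
\[
 \limsup_{\ve\to0}\iint\chi\Bigl(\sum_j\frac{\eta_{j+1}}{\eta_j}-n\Bigr)
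 \le C\rho^{-2}.
\]
The product of the $n$ ratios is $1$. So the bracket is nonnegative, and
it is small only if all the ratios are close to $1$. Thus
$\theta_j=\eta_j/\sum_i\eta_i$ tends to $1/n$ in measure with respect to
$\chi\,dx\,dt$, when first $\ve\to0$ and then $\rho\to\infty$.

The second equation of \eqref{light} gives
\[
 \frac\rho2(\partial_x-\partial_t)\,\ve\log\sum_j\eta_j
 =\sum_ja_j^2\theta_j .
\]
Since $0\le\theta_j\le1$, uniform integrability yields
\[
 \lim_{\rho\to\infty}\limsup_{\ve\to0}\Bigl|
 \frac\rho2\bigl\langle(\partial_x-\partial_t)R_1(\cdot\,;\rho^n),\chi
 \bigr\rangle-\frac1n\iint\chi V^\ve\Bigr|=0 .
\]
Hence both terms converge, to the same limit. This proves the first
claim.

Step 3:
We have $e\pm m=K_\pm+V\ge0$. Integrate \eqref{cons} along the lines
$x\pm t=\mathrm{const}$, and pass to the limit by the first claim.
\end{proof}

\subsection{Two classes of initial data}

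\begin{example}[Semiclassical limit]\label{wkb}
Let $q^\ve(x,0)=q^0(x)$ and $\ve q_t^\ve(x,0)=b^0(x)$, with arbitrary
$q^0\in C^2(\R)$ and $b^0\in C^1(\R)$ whose components sum to zero. Then
(H1) holds, and $e^\ve\pm m^\ve$ converge at $t=0$.

On the initial line the matrix $\mathcal L(x;z)$ of the first equation of
\eqref{lax} does not depend on $\ve$. It is the Lax matrix of the
periodic Toda chain with the data $(q^0(x),b^0(x))$. For
$z\in\Gamma_{k+1}$, the operator it induces on $\wedge^k\C^n$ is
irreducible, with nonnegative off-diagonal entries. Let $\Lambda_k(x;z)$
be the Perron eigenvalue of this operator, that is, the sum of the $k$
largest real parts of the eigenvalues of $\mathcal L(x;z)$. Let
$\omega(x)$ be a positive $C^1$ eigenvector. On a bounded interval, the
functions
\[
 \exp\Bigl(\ve^{-1}\int_0^x\Lambda_k(s;z)\,ds\pm Cx\Bigr)\,\omega(x)
\]
are a supersolution and a subsolution of the induced system if $C$ is
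large. Hence (H2) holds, with
\[
 R_k(y,0;z)=\int_0^y\Lambda_k(s;z)\,ds\qquad(z\in\Gamma_{k+1}).
\]
Theorems~\ref{main} and \ref{energy} thus give the semiclassical limit
for all times. No condition on the shape, decay or analyticity of the
data is needed.
\end{example}

\begin{example}[Partitioning protocol]\label{partition}
Let $q$ solve \eqref{toda} with $\ve=1$. Suppose that its initial data
agree for $x\le-1$ and for $x\ge1$ with two stationary ergodic processes,
each with finite mean energy density. Set
$q^\ve(x,t)=q(x/\ve,t/\ve)$.

Almost surely, Birkhoff's theorem gives (H1) and the convergence of
$e^\ve\pm m^\ve$ at $t=0$, and the Furstenberg--Kesten theorem \cite{FK}
gives (H2). The initial profile is deterministic and is linear on each
half-line. Hence the hydrodynamic limit exists almost surely and is
deterministic. By the definition of $q^\ve$ it is self-similar:
$R_k(sx,st;z)=sR_k(x,t;z)$ for $s>0$.
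\end{example}

\appendix
\section{Proof of Proposition~\ref{ends}}

By Proposition~\ref{limit}(i), only the regions $|z|\ge2$ and
$|z|\le\frac12$ have to be considered. We begin with the first. Since $p$
and $o$ have a common predecessor, it suffices to estimate, for
$p\prec p'$,
\[
 r_k(z)=R_k(p';z)-R_k(p;z)-\sigma h_k(z),\qquad \sigma=(x'+t')-(x+t)>0 .
\]
We put $r_0=r_n=0$, in accordance with $h_0=h_n=0$. Below, $C$ is
independent of $z$ and locally uniform in $p,p'$.

Let $\rho=|z|^{1/n}\ge1$ and $\eta_j=e^{q_j}\rho^{-j}\psi_j$, so that
$\eta_{j+n}=(z/|z|)\eta_j$. By Lemma~\ref{bounds}(ii), this change of
gauge does not affect ultra-discrete limits. On the segment from $p$ to
$p'$, equation \eqref{line} becomes
\begin{equation}\label{gauge}
 \ve\frac{d\eta_j}{dx}=(1+v)\bigl(\rho\,\eta_{j+1}+(b_j+c_j)\eta_j\bigr)
 +(1-v)\rho^{-1}a_{j-1}^2\eta_{j-1}.
\end{equation}
Write the induced system on $\wedge^k\C^n$ as
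\[
 \ve\omega'=\bigl((1+v)(\rho M+B)+E\bigr)\omega .
\]
Here $M$ is induced by the unitary shift. It is normal, and the largest
real part of an eigenvalue of $\rho M$ is $h_k(z)$. The matrix $B$ is
real and diagonal, $\|B\|^2\le CK_+$, and $\|E\|\le CV/\rho$. Note that
$\int(1+v)\,dx=\sigma$.

Step 1:
Estimating the derivative of $\log\|\omega\|$ and using
Lemma~\ref{bounds}(i), we obtain
\begin{equation}\label{upper}
 r_k(z)\le C\qquad(z\in D_k,\ |z|\ge1).
\end{equation}

Step 2:
We show that
\begin{equation}\label{ray}
 0\le r_k(z)\le C/\rho\qquad(z\in\Gamma_{k+1},\ |z|\ge1).
\end{equation}
For such $z$, the matrices $M$ and $E$ have nonnegative entries, and $M$
is irreducible and independent of $\rho$. Let $\pi$ be the positive unit
Perron vector of $M$. Since $M$ is normal,
\[
 M\pi=M^{\top}\pi=\mu\pi,\qquad \rho\mu=h_k(z).
\]
The vector $\pi$ is invariant under the rotations of $\Z/n\Z$, and
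$\sum_j(b_j+c_j)=0$. Hence $\langle B\pi,\pi\rangle=0$.

The top eigenvalue $\mu$ of $\frac12(M+M^\top)$ is simple. Let
$\kappa>0$ be its distance from the next one. For a real unit vector
$\omega$, with component $\omega^\perp$ orthogonal to $\pi$, we have
\[
 \langle(\rho M+B)\omega,\omega\rangle
 \le\rho\mu-\kappa\rho\|\omega^\perp\|^2+3\|B\|\,\|\omega^\perp\|
 \le\rho\mu+\frac{9\|B\|^2}{4\kappa\rho}.
\]
Together with Lemma~\ref{bounds}(i), this gives the upper bound in
\eqref{ray}.

For the lower bound, take the solution with $\omega(p)=\pi$. It stays
positive. Put $s_I=\omega_I/\pi_I$ and $\Psi=\sum_I\pi_I^2\log s_I$. The
contribution of $B$ to $\Psi'$ vanishes, and that of $E$ is nonnegative.
Using $s_J/s_I\ge1+\log s_J-\log s_I$ and $M\pi=M^\top\pi=\mu\pi$, we
find
\[
 \ve\Psi'\ge(1+v)\rho\sum_{I,J}\pi_IM_{IJ}\pi_J\,\frac{s_J}{s_I}
 \ge(1+v)\rho\mu .
\]
Since $\Psi\le\log\|\omega\|+C$, we obtain $r_k\ge0$.

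Step 3:
By \eqref{upper}, $C-r_k$ is a nonnegative harmonic function in
$D_k\cap\{|z|>1\}$. By \eqref{ray} and Harnack's inequality, $r_k$ is
bounded on the part $|z|\ge2$ of the closed half-plane
$(-1)^{k+1}\operatorname{Re}z\ge0$.

The same statement for $k\pm1$ shows that $r_{k-1}$ and $r_{k+1}$ are
bounded on the part $|z|\ge2$ of the opposite half-plane. There
Proposition~\ref{limit}(iii) gives, for $z\notin\R$,
\[
 2r_k\ge-C-\sigma\,(2h_k-h_{k-1}-h_{k+1}).
\]
The last bracket is the difference between the $k$-th and $(k+1)$-st
largest real parts of the roots of $\lambda^n=z$. It is continuous, is
$O(|z|^{1/n})$, and vanishes on $\Gamma_k$.

Consider the two quadrants adjacent to $\Gamma_k$, with the disc
$|z|\le2$ removed. In each of them $r_k$ is harmonic and at least
$-C|z|^{1/n}$, and its lower limits on the boundary are at least $-C$. By
the Phragm\'en--Lindel\"of principle, $r_k\ge-C$ there. Hence $r_k$ is
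bounded for $|z|\ge2$. As $h_k(1/z)=O(|z|^{-1/n})$, this and \eqref{ray}
prove the proposition near $z=\infty$.

Step 4:
Near $z=0$, put $\rho=|z|^{-1/n}$ and $\eta_j=e^{-q_j}\rho^{j}\psi_j$.
Then \eqref{line} becomes
\[
 \ve\frac{d\eta_j}{dx}=(1-v)\bigl(\rho\,\eta_{j-1}+(b_j-c_j)\eta_j\bigr)
 +(1+v)\rho^{-1}a_j^2\eta_{j+1}.
\]
This is \eqref{gauge} with the shift reversed and with $v$, $K_+$
replaced by $-v$, $K_-$. Steps 1--3 apply with $x-t$ and $h_k(1/z)$ in
place of $x+t$ and $h_k(z)$. \qed

\end{document}
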